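\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\T}{\mathcal T}
\newcommand{\bS}{\overline S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\gap}{gap}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The circular law on directed graphs]{The circular law for random discrete matrices on directed graphs without bottlenecks}
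\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place independent random signs on the edges of a fixed regular directed graph with $n$ vertices. We prove that the eigenvalues of the resulting matrix obey the circular law once the degree exceeds a power of $\log n$, provided that no large set has an outflow smaller than a power of $\log n$. No symmetry, expansion or band structure is assumed, and the result holds for all bounded entry laws and for doubly stochastic variance profiles. In particular, it holds on every Cayley digraph of polylogarithmic degree. The proof replaces the usual bound on the least singular value of the whole matrix by a Littlewood-Offord estimate for matrices of polylogarithmic size.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an $n\times n$ doubly stochastic matrix, and let $\xi$ be a fixed bounded complex random variable with mean zero and variance one.

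\begin{definition}[Random matrices with a profile]
Put $b_{ij}:=\sqrt{S_{ij}}$. The random matrix with \emph{profile} $S$ is
$$X:=(b_{ij}\xi_{ij})_{1\le i,j\le n},$$
where the $\xi_{ij}$ are independent copies of $\xi$. It \emph{obeys the circular law} if, as $n\to\infty$, the empirical distribution of its eigenvalues converges weakly in probability to the uniform distribution on the unit disk.
\end{definition}

In the basic example $\xi$ is a random sign and $S$ is the normalized adjacency matrix of a regular directed graph.

The flat profile $S_{ij}=1/n$ was studied by Girko \cite{Gir} and Bai \cite{Bai}. The difficulty is to show that $\det(X-z)$ is not abnormally small. For discrete entries this became possible after the work of Rudelson \cite{Rud}, Tao and Vu \cite{TV1}, and Rudelson and Vershynin \cite{RV} on the least singular value. In particular, the inverse Littlewood-Offord theory of \cite{TV1} led to the circular law for general entry laws \cite{TV2,TVK}; see also \cite{GT}. The law persists for sparse matrices whose support is itself random \cite{RT}.

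A prescribed sparse support is harder. Cook \cite{Cook} and Cook, Hachem, Najim and Renfrew \cite{CHNR} treated profiles with $S_{ij}=O(1/n)$. Tikhomirov \cite[Problems 8 and 9]{Tik1} asked which sparse profiles give the circular law regardless of the entry law. After results for bounded densities \cite{Tik2,Han1}, Han and Song \cite{HS} showed that $\max S_{ij}\to0$ suffices when the concentration function of $\xi$ satisfies a Dini-type condition. Such a condition excludes atoms. For random signs, the sparse results known to us concern one-dimensional bands. Following Jain, Jana, Luh and O'Rourke \cite{JJLO}, Han proved the circular law for periodic block tridiagonal matrices with blocks of size $\gg\log n$ \cite{Han3}, and for ordinary periodic bands of width at least $n^{0.93}$ \cite{Han2}.

Our goal is to establish the following principle.

\medskip
\centerline{\it A discrete random matrix obeys the circular law unless its profile has a bottleneck.}
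\medskip

Symmetry of the profile is not required. The graph may have no short directed cycles at all, so that the determinant depends on cycles of length almost $n$ and cannot be computed by cutting the graph into small pieces.

Section \ref{sec:results} contains the main results and Section \ref{sec:ingredients} the three ingredients of the proof. Applications are derived in Section \ref{sec:appl}. In Section \ref{sec:main} we prove the main theorem from the ingredients, which are established in Sections \ref{sec:resolvent}--\ref{sec:lsv}.

We write $[n]=\{1,\dots,n\}$. For a matrix $M$, we let $M_{A,B}$ be the submatrix with rows $A$ and columns $B$, and $M(A,B)$ the sum of its entries. Likewise $h(A):=\sum_{v\in A}h_v$. The Euclidean norm is $|\cdot|$ and the operator norm is $\|\cdot\|$. Implied constants may depend on $\xi$ and on the spectral parameter $z$. An event holds \emph{with high probability} if it fails with probability $O(n^{-10})$.

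\section{Circular law theorems}\label{sec:results}

Two elementary examples explain our hypotheses. We claim no novelty for them.

\begin{example}\label{ex:small}
Arrange $n/d$ layers of $d$ vertices in a cycle, with $d$ even, and join each vertex to every vertex of the next layer. Let $\xi$ be a random sign. Two given consecutive blocks of $X$ have product zero with probability at least $2^{-2d^2}$. If $d\le\frac12\sqrt{\log n}$, then $X$ is nilpotent with probability $1-o(1)$.
\end{example}

\begin{example}\label{ex:neck}
Take the same graph with $d^3$ layers. Reroute each of the $d^2$ edges between the first two layers through its own chain of $\lceil10\log d\rceil$ complete digraphs (with loops) on $d$ new vertices. To keep the graph $d$-regular, remove an edge $(a,b)$ from each complete digraph, and let the chain enter at $b$ and leave at $a$. If $\P(\xi=0)=1/2$, then with probability $1-o(1)$ every chain has a vanishing link. The original vertices then lie on no cycle, and all but $o(n)$ eigenvalues are zero, although $d\sim n^{1/4}$.
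\end{example}

So one needs both a lower bound on the degree and some connectivity.

\begin{definition}[No bottlenecks]
A doubly stochastic matrix $S'$ is \emph{$W$-connected} if its entries are at most $1/W$ and
$$S'(A,A^c)\ge\tfrac14\min(|A|,|A^c|,W)\qquad\text{for all }A\subset[n].$$
\end{definition}

The inequality is automatic when $|A|\le W/2$. For larger sets it asks only for an outflow of order $W$, whereas expansion would ask for one of order $|A|$. Let $u(z)$ be the logarithmic potential of the circular law, equal to $(|z|^2-1)/2$ for $|z|\le1$ and to $\log|z|$ otherwise.

\begin{theorem}[Circular law]\label{thm:main}
There is an absolute constant $C_0$ such that the following holds, with $W:=(\log n)^{C_0}$. Let $S$ be doubly stochastic with entries at most $1/W$. Suppose that $S$ is $W$-connected or, more generally, that $S\ge n^{-10}S'$ entrywise for some $W$-connected $S'$. Then $X$ obeys the circular law. Moreover, for every fixed $z\neq0$,
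\begin{equation}\label{eq:logdet}
\frac1n\log|\det(X-z)|\to u(z)\quad\text{in probability.}
\end{equation}
\end{theorem}

On Cayley digraphs the connectivity hypothesis can be dropped.

\begin{corollary}[Cayley digraphs]\label{cor:cayley}
There is an absolute constant $C$ such that the following holds. Let $\mathbb G$ be any group of order $n$, and let $T\subset\mathbb G$ be any set of size $d\ge(\log n)^C$. Let $S_{x,y}=1/d$ if $x^{-1}y\in T$, and $S_{x,y}=0$ otherwise. Then $X$ obeys the circular law.
\end{corollary}

This includes periodic band matrices of any shape and in any dimension, for instance the one-sided band $T=\{1,\dots,d\}\subset\Z/n\Z$. It also covers very long products.

\begin{corollary}[Long products]\label{cor:prod}
There is an absolute constant $c>0$ such that the following holds. Let $X_1,\dots,X_L$ be independent $d\times d$ matrices whose entries are independent copies of $\xi/\sqrt d$, where $1\le L\le\exp(d^c)$. Let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $X_1\cdots X_L$. As $d\to\infty$, the empirical distribution of the numbers $|\lambda_i|^{2/L}$ converges in probability to the uniform distribution on $[0,1]$.
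\end{corollary}

\begin{remark}
By Example \ref{ex:small}, the degree condition in Corollary \ref{cor:cayley} is optimal up to the value of $C$, which we have not optimized. The connectivity condition in Theorem \ref{thm:main} is sufficient but not necessary; we do not classify all profiles which obey the circular law.
\end{remark}

\section{The three ingredients}\label{sec:ingredients}

Fix $z\ne0$, and put
$$\ell:=\log n,\quad K:=\lceil\ell^2\rceil,\quad p:=W^{-1/5},\quad\delta:=W^{-1/10},\quad\eps:=n^{-3},\quad\tau:=e^{-n^2}.$$
Exponents written as $\ell^{O(1)}$ are absolute and do not depend on $C_0$. A quantity is \emph{negligible} if it is $O(\delta\ell^{O(1)})$. Only finitely many such exponents occur, so we can take $C_0$ so large that all negligible quantities are $o(\ell^{-10})$.

\subsection{Rows in different bases}
The first ingredient is a least singular value bound in which each row has independent coordinates in a basis of its own.

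\begin{theorem}\label{thm:lsv}
There is $c=c(\xi)>0$ such that the following holds for all large $r$ and all $\kappa\ge r$. For $1\le k\le r$, let $a_k\in\C^r$ be a row vector and $B_k$ an invertible $r\times r$ matrix, with $|a_k|,\|B_k\|,\|B_k^{-1}\|\le\kappa$. Let $M$ have rows
$$M_k=a_k+(\xi_{k1},\dots,\xi_{kr})B_k.$$
Then $\P(\sigma_{\min}(M)\le\kappa^{-12r^2})\le e^{-cr}$.
\end{theorem}

It is essential that there is no upper bound on $\kappa$. We shall have $r\approx\ell^2$, while $\kappa$ may be exponentially large in $n$.

\subsection{Large minors}
Put $\bS:=(S+S')/2$ and $w(A):=\bS(A,A^c)=\bS(A^c,A)$. Then
\begin{equation}\label{eq:w}
\tfrac12S\le\bS\le n^{10}S,\qquad w(A)\ge\tfrac18\min(|A|,|A^c|,W).
\end{equation}
We apply R\"acke's decomposition theorem \cite{Rae} to the undirected network with capacities $\bS+\bS^T$. It gives a laminar family $\T$ of nonempty proper subsets of $[n]$, such that any demand respecting the cuts in $\T$ can be routed with congestion $\ell^{O(1)}$. In particular, for every $h\in\R^n$ with sum zero and every $A\subset[n]$,
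\begin{equation}\label{eq:racke}
|h(A)|\le\ell^{O(1)}\|h\|_\T\,w(A),\qquad\text{where }\|h\|_\T:=\max_{B\in\T}\frac{|h(B)|}{w(B)}.
\end{equation}
Since $\T$ is laminar, $|\T|\le2n$, and we may relabel $[n]$ so that its members are intervals. Call $A\in\T$ \emph{large} if $|A|,|A^c|\ge W$. By \eqref{eq:w},
\begin{equation}\label{eq:smallcut}
|h(A)|\le8\|h\|_\infty w(A)\quad\text{if $A\in\T$ is not large.}
\end{equation}

\begin{definition}[Good triples]
A set $D\subset[n]$ is \emph{thin} for a nonnegative matrix $M$ if $M(v,D)+M(D,v)\le\delta$ for all $v$ and, for every large $A$, the pairs in $(A\times A^c)\cup(A^c\times A)$ with an endpoint in $D$ have total $M$-weight at most $\delta w(A)$.

Let $I,J\subset[n]$ have equal size, and let $Q$ be a nonnegative matrix. The triple $(I,J,Q)$ is \emph{good} if
\begin{itemize}
\item[(G1)] $I\cup J$ is thin for $\bS$ and for $Q$;
\item[(G2)] $\big||A\cap I|-|A\cap J|\big|\le\delta w(A)$ for all large $A$;
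\item[(G3)] the row and column sums of $Q$ are within $\delta$ of $1$, and $|Q(A,A^c)-w(A)|\le\delta w(A)$ for all $A\subset[n]$;
\item[(G4)] $S_{ij}\ge n^{-30}$ on the support of $Q$.
\end{itemize}
\end{definition}

A \emph{matching} $\mathcal M$ is a set of positions in distinct rows and distinct columns. We write $Y^{\mathcal M}$ for the matrix $Y$ with those rows and columns removed.

\begin{proposition}[Large minors]\label{prop:minor}
Let $(I,J,Q)$ be a deterministic good triple and $Y:=(X-z)_{I^c,J^c}$. With high probability there is a matching $\mathcal M\subset\supp Q\cap(I^c\times J^c)$ such that
$$\log|\det Y^{\mathcal M}|-20\ell|\mathcal M|\ge nu(z)-o(n).$$
The estimates are uniform in the triple.
\end{proposition}

Thus the determinant has the right size once a tiny continuous noise is placed on the support of $Q$, and this remains true after the deletion of $I$ and $J$.

\subsection{Trading noise for deletions}\label{sub:process}
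The last ingredient says that we may add such a noise, if we pay for it with occasional deletions.

For each $i$, draw $K_0:=\lceil W^{1/4}\rceil$ columns independently from the distribution $\bS(i,\cdot)$, and let $Q_{ij}$ be the proportion of draws equal to $j$. Let $\Gamma$ and $(g_{ij})$ be independent matrices of independent standard complex Gaussians. Split $[n]$ into intervals with lengths in $[K,2K)$, called \emph{batches}. Start with
$$Y_0:=X-z+\tau\Gamma,\qquad I=J=\emptyset,$$
and treat the batches in turn. For a batch $\Lambda$ of size $r$, do the following.
\begin{itemize}
\item Step 1. If $\bS(k,J)>1/2$ for some $k\in\Lambda$, skip the batch. Otherwise, for each $k\in\Lambda$, choose by a fixed rule $r$ disjoint subsets of $J^c$, each of $\bS(k,\cdot)$-mass at least $1/(4r)$. This can be done greedily, as $\bS_{kj}\le1/W$. Independently draw one column $j$ from each subset, with probability proportional to $\bS_{kj}$. The resulting set $J_k$ has size $r$, and
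\begin{equation}\label{eq:Jk}
\P(j\in J_k\mid\text{earlier steps})\le4r\bS_{kj}.
\end{equation}
\item Step 2. With probability $1-p$, \emph{smooth} the batch: add $\eps b_{kj}g_{kj}$ to the entry $(k,j)$ for all $k\in\Lambda$ and all $j\in N_k:=J_k\cup\{j:Q_{kj}>0\}$. Otherwise \emph{delete} it: pick $k\in\Lambda$ uniformly, replace the $r$ rows of $\Lambda$ by the vectors $b_{kj}e_j$ with $j\in J_k$, and add $\Lambda$ to $I$ and $J_k$ to $J$.
\end{itemize}
Call the final matrix $Y_*$. All the random choices are independent of $X$.

\begin{proposition}[Exchange]\label{prop:exchange}
$\E\log|\det Y_0|\ge\E\log|\det Y_*|-o(n)$.
\end{proposition}

Informally, smoothing helps only when the discrete rows of the batch happen to cancel the determinant. By the Littlewood-Offord inequality this is rare, but we have no useful bound on how deep the cancellation can be. Theorem \ref{thm:lsv} bounds the depth in terms of the condition numbers of certain $r\times r$ matrices, which we cannot bound either. However, large condition numbers also make a deletion \emph{decrease} the determinant. The two effects offset each other, so these numbers never have to be estimated. This comparison of two local modifications is in the spirit of the enhancement method of Aizenman and Grimmett \cite{AG}.

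The term $\tau\Gamma$ serves only to make logarithms integrable. Every matrix $Y$ which the process can produce at a given step, by smoothing or by deleting, satisfies
\begin{equation}\label{eq:L2}
\E\log^2|\det Y|=O(n^6).
\end{equation}
Indeed, up to sign, $\det Y$ is the product of the weights $b_{kj}$ of the replaced rows and the minor on $I^c\times J^c$. The weights are handled by \eqref{eq:w} and \eqref{eq:Jk}. The modulus of the minor is a product of at most $n$ distances from a row to the span of the preceding rows. Thanks to $\tau\Gamma$, the logarithm of each distance has $L^2$ norm $O(n^2)$. By Cauchy-Schwarz, events of probability $O(n^{-10})$ therefore contribute $O(n^{-2})$ to $\E\log|\det Y|$.

\section{Some quick applications}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:cayley}]
The matrix $X$ is a direct sum of identically distributed blocks, one for each coset of the subgroup generated by $T$. So we may assume that $T$ generates $\mathbb G$. Choose $C$ so that $d>40W^2$, and choose a generating set $T_0\subset T$ of size at most $\log_2n$. Let $S'$ be the random walk which gives weight $1/(2W)$ to each element of $T_0$ and spreads the remaining weight, which is at least $1/2$, uniformly over $T$. Its entries are at most $1/W$, and $S'\le nS$. We check the cuts by the argument of Coulhon and Saloff-Coste \cite{CS}.

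Suppose that $|A|\le n/2$ and $S'(A,A^c)<\frac14\min(|A|,W)$. The uniform part of the walk shows that $|A|>d/2$. The function $\partial(s):=|As\setminus A|$ is subadditive and invariant under inversion. The symmetric set $B:=\{s:\partial(s)\le W^2\}$ contains the identity, all of $T_0$, and at least half of $T$. Balls of radius one about every third point of a geodesic are disjoint, so $|B^{3k+1}|\ge\min(n,kd/2)$. For $k:=\lceil4|A|/d\rceil$ this is at least $2|A|$. By averaging, some $s\in B^{3k+1}$ has $\partial(s)\ge|A|/2$. Hence
$$|A|/2\le(3k+1)W^2\le20|A|W^2/d,$$
a contradiction. So $S'$ is $W$-connected and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prod}]
Take $\mathbb G=\Z/L\Z\times\Z/d\Z$ and $T=\{1\}\times\Z/d\Z$. Then $\det(z-X)=\det(z^L-X_1\cdots X_L)$, so the eigenvalues of $X$ are the $L$th roots of the $\lambda_i$. Under the circular law, $|z|^2$ is uniform on $[0,1]$.
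\end{proof}

\section{Proof of the circular law}\label{sec:main}

Here we deduce Theorem \ref{thm:main} from Propositions \ref{prop:minor} and \ref{prop:exchange}.

\begin{lemma}\label{lem:good}
With high probability no batch is skipped and the final triple $(I,J,Q)$ is good.
\end{lemma}

\begin{proof}
We use the martingale Chernoff bound: if adapted variables lie in $[0,b]$ and their conditional means sum to at most $\mu$, then their sum is $O(\mu+b\ell)$ with probability $1-n^{-20}$. By \eqref{eq:Jk}, a column $j$ enters $J$ at the batch $\Lambda$ with conditional probability at most $4p\bS(\Lambda,j)$. So for fixed weights $h\ge0$, with probability $1-n^{-20}$,
$$h(I)+h(J)=O\big(p\,h([n])+K\ell\|h\|_\infty\big).$$
First take $h_j=\bS_{vj}+\bS_{jv}$, and then let $h_j$ be the $\bS$-weight of the pairs at $j$ which cross a large set $A$. As $w(A)\ge W/8$, this gives thinness for $\bS$, with $O(p)$ in place of $\delta$. In particular no batch is skipped. The matrix $Q$ is independent of $(I,J)$ and has mean $\bS$, and $\delta^2K_0\gg\ell$. So Chernoff's bound gives thinness for $Q$, as well as the claim on its column sums.

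A large $A$ is an interval, so at most two batches meet both $A$ and $A^c$. Any other batch changes $|A\cap I|-|A\cap J|$ only through columns drawn from the opposite side of the cut. The conditional means of the numbers of such columns sum to at most $8pw(A)$. This gives (G2).

For a given $A$, the cut estimate in (G3) fails with probability at most $2\exp(-\delta^2K_0w(A)/3)$. Every nontrivial cut has $w(A)\ge1/8$, so by Karger's cut counting bound \cite{Kar} there are $n^{O(x)}$ sets with $w(A)\le x$, for $x\ge1/8$. The union bound gives (G3). Finally, $S_{ij}<n^{-30}$ implies $\bS_{ij}<n^{-20}$, which gives (G4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a standard complex Gaussian $g$ and scalars $a,b$, Jensen's formula gives
\begin{equation}\label{eq:jensen}
\E\log|a+bg|\ge\max(\log|a|,\E\log|bg|)\ge\max(\log|a|,\log|b|-1).
\end{equation}
By Lemma \ref{lem:good} and independence, with high probability there is a matching $\mathcal M$ as in Proposition \ref{prop:minor} for the final triple. It does not depend on the Gaussians. Integrate the Gaussians one at a time using \eqref{eq:jensen}, keeping the coefficient of $g_{ij}$ for $(i,j)\in\mathcal M$ and the constant term for all the others. By (G4), $\eps b_{ij}\ge n^{-18}$ on $\mathcal M$. Thus
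$$\E_{g,\Gamma}\log|\det(Y_*)_{I^c,J^c}|\ge\log|\det Y^{\mathcal M}|-20\ell|\mathcal M|\ge nu(z)-o(n).$$
The weights of the replaced rows lower the expectation by at most $4p\sum_{k,j}\bS_{kj}\log(1/b_{kj})$, which is $O(pn\ell)$ by \eqref{eq:w}. By \eqref{eq:L2} and Proposition \ref{prop:exchange},
$$\E\log|\det Y_0|\ge nu(z)-o(n).$$

On the other hand, Lemma \ref{lem:res}(a) below, with $I=J=\emptyset$, gives $\log|\det(X-z)|\le nu(z)+o(n)$ with high probability. Also $|\det Y_0-\det(X-z)|\le e^{-n^2/2}$ with high probability, so the same upper bound holds for $Y_0$. By \eqref{eq:L2} and Markov's inequality, $\frac1n\log|\det Y_0|\to u(z)$ in probability, and \eqref{eq:logdet} follows.

Since $\sum|X_{ij}|^2=O(n)$, convergence \eqref{eq:logdet} for almost every $z$ implies the circular law, by the replacement principle \cite[Theorem 2.1]{TVK}.
\end{proof}

\section{Properties of the resolvent}\label{sec:resolvent}

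In this section and the next, $D:=I\cup J$, $V:=D^c$, $Y:=(X-z)_{I^c,J^c}$ and $\eta_0:=\ell^{-5}$. For $i\notin I$ and $j\notin J$ put
$$\alpha_i:=\eta_0^2(\eta_0^2+YY^*)^{-1}_{ii},\qquad\beta_j:=\eta_0^2(\eta_0^2+Y^*Y)^{-1}_{jj},$$
and extend $\alpha$ and $\beta$ by zero. They take values in $[0,1]$, and their sums agree when $|I|=|J|$.

\begin{lemma}\label{lem:res}
Let $I,J$ be deterministic sets of equal size, with $D$ thin for $\bS$. With high probability:
\begin{itemize}
\item[(a)] $\frac12\log\det(\eta_0^2+YY^*)=nu(z)+o(n)$;
\item[(b)] for $v\in V$, we have $\alpha_v\le2\eta_0$ and $\alpha_v-\beta_v$ is negligible;
\item[(c)] for large $A$, the difference between $\alpha(A)-\beta(A)$ and $|A\cap J|-|A\cap I|$ is a negligible multiple of $w(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\eta_0\le\eta\le\ell$, let
$$H:=\begin{pmatrix}0&Y\\-Y^*&0\end{pmatrix},\qquad G:=(\eta+H)^{-1}.$$
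We index these matrices by the rows $i\notin I$ and the columns $\bar j$, $j\notin J$, and write $S_{i\bar j}=S_{\bar ji}=S_{ij}$, with $S_{xy}=0$ for two indices of the same kind. Then $\|G\|\le1/\eta$, the diagonal of $G$ is positive, and at $\eta=\eta_0$ we have $\alpha_i=\eta G_{ii}$ and $\beta_j=\eta G_{\bar j\bar j}$. Put $t:=|z|^2$.

\emph{Concentration.} Changing $\xi_{ij}$ changes $H$ by a matrix $\Delta$ with two entries of size $O(b_{ij})$. The new resolvent $G'$ satisfies $G'-G=G(-\Delta+\Delta G'\Delta)G$. So for a fixed matrix $B$, with $Z:=GBG$, the change in $\tr(BG)$ is at most
$$\ell^{O(1)}\Big(b_{ij}(|Z_{i\bar j}|+|Z_{\bar ji}|)+S_{ij}(|Z_{ii}|+|Z_{\bar j\bar j}|)\Big).$$
The squares of these bounds sum to at most
\begin{equation}\label{eq:var}
\ell^{O(1)}W^{-1}\tr(BB^*).
\end{equation}
If the squares of the largest one-coordinate changes of a real function of independent variables sum to at most $\sigma^2$ at every point, then the function deviates from its mean by $x$ with probability at most $2e^{-x^2/2\sigma^2}$ \cite[Theorem 6.7]{BLM}. Hence, with high probability, all entries of $G-\E G$ are negligible. By a net argument this holds for all $\eta$ at once.

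\emph{The mean.} Write $H=\E H+\tilde H$. Expanding $G$ to second order in the entry $\tilde H_{xy}$ gives
\begin{equation}\label{eq:stein}
\E\tilde H_{xy}G_{yx'}=S_{xy}\E G_{yy}G_{xx'}+O\big(S_{xy}\E|G_{yx}G_{yx'}|+S_{xy}^{3/2}\ell^{O(1)}\big).
\end{equation}
The errors have a negligible sum over $y$, because $S_{xy}\le1/W$ and $\sum_y|G_{yx}G_{yx'}|\le\eta^{-2}$. Put $a_x:=\eta+\sum_yS_{xy}\E G_{yy}$. By concentration, $(\diag(a_x)+\E H)\E G$ differs from the identity by a matrix with negligible entries. The first factor is block diagonal, with blocks of size at most two, and its inverse has norm at most $1/\eta$. Therefore $\E G_{\bar ji}$ is negligible for $i\ne j$, and for $v\in V$, up to negligible errors,
$$\E G_{vv}=\frac{a_{\bar v}}{a_va_{\bar v}+t},\qquad\E G_{\bar v\bar v}=\frac{a_v}{a_va_{\bar v}+t}.$$
Let $a_+$ and $a_-$ be the largest and smallest of the $a_x$. Both fractions lie between $a_-/(a_+a_-+t)$ and $a_+/(a_+a_-+t)$. Substitute this in the definition of $a_x$, and use thinness to discard the indices from $D$. We get
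$$\frac{\eta_-}{a_-}\le1-\frac1{a_+a_-+t}\le\frac{\eta_+}{a_+},$$
where $\eta_\pm-\eta$ are negligible. Thus $a_+/a_-\le\eta_+/\eta_-$. Let $a(\eta)$ be the positive solution of $a=\eta+a/(a^2+t)$. The last display also shows that $\sqrt{a_+a_-}=a(\eta')$ for some $\eta'\in[\eta_-,\eta_+]$. Since $a(\eta)$ increases and $a(\eta)/\eta$ decreases, every $a_x-a(\eta)$ is negligible. So, with high probability and for all $v\in V$, both $G_{vv}$ and $G_{\bar v\bar v}$ differ negligibly from
$$m(\eta):=a(\eta)-\eta=\frac{a(\eta)}{a(\eta)^2+t}\le1.$$
This proves (b).

The function $L(\eta):=\frac12\log\det(\eta^2+YY^*)$ has derivative $\sum_iG_{ii}$. Thinness gives $|D|\le\delta n$, so $L'(\eta)/n-m(\eta)$ is negligible and $L(\ell)=n\log\ell+o(n)$. The function $\frac12(\log(a^2+t)-m^2)$ has derivative $m$, equals $\log\ell+o(1)$ at $\eta=\ell$, and tends to $u(z)$ as $\eta\to0$. Integration proves (a).

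\emph{Cuts.} Take $\eta=\eta_0$. We have $\alpha_i=1-\sum_jY_{ij}G_{\bar ji}$ and $\beta_j=1-\sum_iY_{ij}G_{\bar ji}$. With $\chi_{ij}:=1_A(i)-1_A(j)$, it follows that
$$\alpha(A)-\beta(A)=|A\cap J|-|A\cap I|-\Psi,\qquad\Psi:=\sum_{i\notin I,\,j\notin J}\chi_{ij}X_{ij}G_{\bar ji}.$$
By \eqref{eq:stein}, $\E X_{ij}G_{\bar ji}$ is always $O(\ell^{O(1)}S_{ij})$. For distinct $i,j\in V$ it equals $m^2S_{ij}$, up to a negligible multiple of $S_{ij}$. Double stochasticity gives $\sum_{i,j\in[n]}\chi_{ij}S_{ij}=0$. By thinness, $\E\Psi$ is a negligible multiple of $w(A)$.

Finally, $\Psi=\tr(BG)$ with $B_{i\bar j}=\chi_{ij}X_{ij}$, and $\tr(BB^*)=O(w(A))$. The dependence of $B$ on $\xi_{ij}$ adds $O(|\chi_{ij}|b_{ij}/\eta)$ to the change estimated in \eqref{eq:var}. So we may take $\sigma^2=\ell^{O(1)}w(A)$ in the concentration inequality. As $w(A)\ge W/8$, with high probability $|\Psi-\E\Psi|\le\delta w(A)$ for all large $A$. This proves (c).
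\end{proof}

\section{Flows and large minors}\label{sec:minor}

We now prove Proposition \ref{prop:minor}. By the Cauchy-Binet formula, Lemma \ref{lem:res}(a) says that $Y$ has large minors. In the corresponding weighted sum, row $i$ is omitted with frequency $\alpha_i$ and column $j$ with frequency $\beta_j$. We need the omitted rows and columns to be matched inside $\supp Q$. We first arrange this on average and then round.

For a matrix $f$, let $\dv f$ be the vector of its row sums minus its column sums. Thus $(\dv f)(A)=f(A,A^c)-f(A^c,A)$.

\begin{lemma}\label{lem:route}
Let $h\in\R^n$ be supported on $V$ and have sum zero. Then $h=\dv f$ for some $f$ supported on $V\times V$ with $0\le f\le\ell^{O(1)}\|h\|_\T Q$.
\end{lemma}

\begin{proof}
By \eqref{eq:racke}, (G3) and the max-flow min-cut theorem, there is such a flow $f_0$ if we ignore the condition on the support. Let $f'$ be its restriction to the pairs with an endpoint in $D$, and let $h':=\dv f'$. Then $f_0-f'$ is supported on $V\times V$ and has divergence $h-h'$. In particular $h'$ is supported on $V$. By thinness for $Q$ and \eqref{eq:smallcut}, $\|h'\|_\T\le\delta\ell^{O(1)}\|h\|_\T\le\frac12\|h\|_\T$. Now repeat with $h'$ and sum the geometric series.
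\end{proof}

\begin{lemma}\label{lem:transport}
Put $\theta:=\ell^{-2}$, and assume the conclusions of Lemma \ref{lem:res}. There are a vector $y\in[0,1/K]^n$ supported on $V$, and a matrix $\pi\ge0$ supported on $\supp Q\cap(I^c\times J^c)$, whose row and column sums are
$$\alpha_i^*:=(1-\theta)\alpha_i+\theta(1-y_i)\quad(i\notin I),\qquad\beta_j^*:=(1-\theta)\beta_j+\theta(1-y_j)\quad(j\notin J).$$
\end{lemma}

\begin{proof}
Let $\tilde\alpha:=(1-\theta)\alpha+\theta1_{I^c}$, $\tilde\beta:=(1-\theta)\beta+\theta1_{J^c}$ and $\theta':=\theta(1-\frac1{2K})$. Define
$$\pi^0_{ij}:=\begin{cases}\theta'Q_{ij}&i,j\in V,\\ \tilde\alpha_iQ_{ij}/Q(i,V)&i\in J\setminus I,\ j\in V,\\ \tilde\beta_jQ_{ij}/Q(V,j)&i\in V,\ j\in I\setminus J,\end{cases}$$
and $\pi^0_{ij}:=0$ otherwise. By (G1) and (G3), the row and column sums of $\pi^0$ at the vertices of $V$ are $\theta'+O(\delta)$, and $(\dv\pi^0)(A)=O(\delta w(A))$ for large $A$.

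The vector $h:=\tilde\alpha-\tilde\beta-\dv\pi^0$ vanishes on $D$ and has sum zero. Lemma \ref{lem:res}(b) shows that $\|h\|_\infty$ is negligible. Together with Lemma \ref{lem:res}(c), (G2) and \eqref{eq:smallcut}, this shows that $\|h\|_\T$ is negligible. Take $f$ from Lemma \ref{lem:route} and put $\pi:=\pi^0+f$. For $v\in V$, define $y_v$ by $\theta y_v=\tilde\alpha_v-\pi(v,[n])$. Since $\dv\pi=\tilde\alpha-\tilde\beta$, all row and column sums are as stated. Finally $y_v=\frac1{2K}+O(\eta_0/\theta)\in[0,1/K]$.
\end{proof}

For the rounding, define the capacity of a polynomial $F$ with nonnegative coefficients by
$$\Cp_x(F):=\inf_{s>0}\frac{F(s)}{\prod_es_e^{x_e}}.$$
Its logarithm is concave in $x$. If $x$ is the exponent vector of a monomial, then $\Cp_x(F)$ is at least the coefficient of that monomial. We use the following inequality of Anari and Oveis Gharan \cite{AO} (see also \cite{GL}). If $F,F'$ are multiaffine real stable polynomials with nonnegative coefficients $F_E,F'_E$, and $0\le x_e\le1$, then
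\begin{equation}\label{eq:AO}
\sum_EF_EF'_E\ge\Cp_x(F)\Cp_x(F')\prod_ex_e^{x_e}(1-x_e)^{1-x_e}.
\end{equation}
Nonzero polynomials of the form $\det(\sum_es_ev_ev_e^*)$ satisfy these hypotheses.

\begin{proof}[Proof of Proposition \ref{prop:minor}]
By Chernoff's bound, a random partition of $[n]$ into $K$ classes is likely to satisfy $S(v,B),S(B,v)\le2/K$ for all vertices $v$ and classes $B$. Fix such a partition. By the matrix Bernstein inequality \cite{Tro}, with high probability $\|X_{B,B}\|\le|z|/2$ for each class. Then
\begin{equation}\label{eq:crude}
|\det(X-z)_{B',B'}|\ge(|z|/2)^{|B'|}\ge e^{-O(n)}
\end{equation}
whenever $B'$ lies in a single class. Assume this and the conclusions of Lemma \ref{lem:res}, and take $\pi,y$ from Lemma \ref{lem:transport}. The total mass of $\pi$ is $O(\theta n)$. By shifting mass around cycles, we may assume that its support is a forest in the bipartite graph of rows and columns.

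Let $Z$ be the $I^c\times J^c$ matrix equal to $n^{-41/2}$ on this forest and to zero elsewhere. In variables $(s_i)_{i\notin I}$ and $(s'_j)_{j\notin J}$, put
$$F:=\det(\diag(s)+Y\diag(s')Y^*),\qquad F':=\det(\diag(s')+Z^*\diag(s)Z).$$
Consider the monomial containing the $s_i$ with $i\in I'$ and the $s'_j$ with $j\notin J'$, where $|I'|=|J'|$. By Cauchy-Binet, its coefficients in $F$ and $F'$ are $|\det Y_{I^c\setminus I',J^c\setminus J'}|^2$ and $|\det Z_{I',J'}|^2$. A forest has at most one perfect matching. So the left side of \eqref{eq:AO} is
$$\Sigma:=\sum_{\mathcal M}n^{-41|\mathcal M|}|\det Y^{\mathcal M}|^2,$$
where $\mathcal M$ ranges over the matchings of the forest. We take $x:=(\alpha^*,1-\beta^*)$ and estimate the three factors on the right.

The product is $e^{-o(n)}$, since $\alpha^*$ and $\beta^*$ have sum $O(\theta n)$. The row and column sums of $\pi$ are at most one, so $\pi$ is a convex combination of matchings. By concavity, $\log\Cp_x(F')\ge-O(\theta n\ell)=-o(n)$.

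Write $x=(1-\theta)x^1+\theta x^2$, with $x^1=(\alpha,1-\beta)$ and $x^2=(1-y,y)$. In logarithmic coordinates $\log F$ is convex, and its gradient at $s\equiv\eta_0^2$, $s'\equiv1$ is $x^1$. The infimum defining $\Cp_{x^1}(F)$ is therefore attained there, and
$$\log\Cp_{x^1}(F)\ge\log\det(\eta_0^2+YY^*)=2nu(z)+o(n).$$
Next, choose a class uniformly, and form $B'$ by keeping each of its vertices $v$ with probability $Ky_v$. Then $B'\subset V$, and $x^2$ is the mean of the exponent vector $(1-1_{B'},1_{B'})$. By \eqref{eq:crude}, $\log\Cp_{x^2}(F)\ge-O(n)$.

Concavity and \eqref{eq:AO} now give $\log\Sigma\ge2nu(z)-o(n)$. The forest has at most $2n$ edges, so $\sum_{\mathcal M}n^{-|\mathcal M|}\le e^2$. Hence some matching has $n^{-40|\mathcal M|}|\det Y^{\mathcal M}|^2\ge e^{-2}\Sigma$, as required.
\end{proof}

\section{The exchange inequality}\label{sec:exchange}

In this section we prove Proposition \ref{prop:exchange}, assuming Theorem \ref{thm:lsv}. It suffices to show that treating one batch increases $\E\log|\det|$ by at most $o(1)$, uniformly in the batch.

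Let $\Lambda$ be the batch and $r$ its size. Condition on $\Gamma$, on the earlier steps and on all rows outside $\Lambda$. We may assume that $\Lambda$ is not skipped. As a function of the rows in $\Lambda$, the determinant factors through the quotient of $\C^n$ by the other rows. So there is a linear map $\Phi:\C^n\to\C^r$ such that the determinant with rows $(x_k)_{k\in\Lambda}$ equals $\det(\Phi x_k)_{k\in\Lambda}$. Put
$$h_{k0}:=\Phi(-ze_k+\tau\Gamma_k),\qquad h_{kj}:=b_{kj}\Phi e_j\quad(1\le j\le n),$$
where $\Gamma_k$ is the $k$th row of $\Gamma$. Before and after smoothing, the images of row $k$ are
$$y_k^0:=h_{k0}+\sum_j\xi_{kj}h_{kj},\qquad y_k:=y_k^0+\eps\sum_{j\in N_k}g_{kj}h_{kj}.$$
Write $\Delta_0:=|\det(y_k^0)|$ and $\Delta_1:=|\det(y_k)|$.

For an outcome $\mathbf J=(J_k)_{k\in\Lambda}$ of Step 1, let $B_k$ be the $r\times r$ matrix with rows $h_{kj}$, $j\in J_k$. It is almost surely invertible, because of $\tau\Gamma$. The mean logarithm of the determinant after a deletion is
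$$\phi(\mathbf J):=\frac1r\sum_{k\in\Lambda}\log|\det B_k|.$$
Define $\gap(\mathbf J):=\E(\log\Delta_1\mid\mathbf J)-\phi(\mathbf J)$. Treating the batch changes the conditional expectation of $\log|\det|$ by
\begin{equation}\label{eq:change}
\E\log(\Delta_1/\Delta_0)-p\,\E\gap(\mathbf J).
\end{equation}
Let $\mathcal G$ be the event that $|g_{kj}|\le n$ for all $k\in\Lambda$ and all $j$.

\begin{lemma}[Cancellation is rare]\label{lem:rare}
$\P(\mathcal G\text{ and }\log(\Delta_1/\Delta_0)>r/n)=O(rW^{-1/4})$.
\end{lemma}

\begin{proof}
Smooth the rows one at a time. When we reach row $k$, the determinant is $c_0+\sum_j\xi_{kj}c_j$, where the $c_j$ are independent of $(\xi_{kj})_j$ and of $N_k$. Smoothing adds $\eps\sum_{j\in N_k}g_{kj}c_j$. Take the $\lceil\sqrt W\rceil$ indices $j\ge1$ with the largest $|c_j|$, and let $c^*$ be the smallest of these moduli. By \eqref{eq:Jk}, the set $N_k$ contains one of these indices with probability $O((K_0+r)W^{-1/2})=O(W^{-1/4})$. If it does not and $\mathcal G$ holds, the added term has modulus at most $c^*/n$. If $c^*=0$ there is then no change. If $c^*>0$, Lemma \ref{lem:lazy} below and the Erd\H os-Littlewood-Offord inequality \cite{Erd} give
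$$\P\Big(\Big|c_0+\sum_j\xi_{kj}c_j\Big|\le c^*\Big)=O(W^{-1/4}).$$
Outside these events, the modulus of the determinant grows by a factor of at most $1+1/n$.
\end{proof}

\begin{lemma}[The gap bounds the depth]\label{lem:depth}
There is a constant $C_1$ such that the following holds. Fix any possible outcome $\mathbf J^*$, and put $\Theta:=\gap(\mathbf J^*)+C_1r\ell$. Then $\Theta\ge\ell$, and with high probability $\log(\Delta_1/\Delta_0)\le O(r^4\Theta)$.
\end{lemma}

In the conclusion, $\Delta_1$ is formed with the random outcome $\mathbf J$, not with $\mathbf J^*$.

\begin{proof}
Let the $B_k$ correspond to $\mathbf J^*$. Multiplying all the vectors $h_{kj}$ of one row $k$ by a scalar affects neither the gap nor $\Delta_1/\Delta_0$. So we may assume that $|\det B_k|=1$ for all $k$, and thus $\phi(\mathbf J^*)=0$. For $k\ne l$ put
$$m_{kl}:=\max_{0\le j\le n}|h_{kj}B_l^{-1}|,\qquad m:=\max_{k\ne l}m_{kl}.$$
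Hadamard's inequality, applied to $B_kB_l^{-1}$, gives $m_{kl}\ge1$.

We first bound $m$ in terms of the gap. Condition on $\mathbf J=\mathbf J^*$ and fix $k$. Let $g_l:=(g_{lj})_{j\in J_l}$. The determinant is affine in each $g_l$. So by \eqref{eq:jensen}, replacing $y_l$ by $\eps g_lB_l$ for each $l\ne k$ does not increase $\E\log\Delta_1$. For fixed $y\in\C^r$, consider
$$f:=\det\big(y,(g_lB_l)_{l\ne k}\big).$$
Up to a factor depending only on $y$ and $r$, the quantity $\E|f|^2$ is the mixed discriminant of the covariance matrices of the $g_lB_l$ on $\C^r/\C y$. By Alexandrov's inequality \cite{Ale}, a mixed discriminant of positive semidefinite matrices is at least the geometric mean of their determinants. If all $r-1$ matrices were equal to $B_l$, we would have $\E|f|^2=(r-1)!\,|yB_l^{-1}|^2$. Therefore
$$\E|f|^2\ge\prod_{l\ne k}|yB_l^{-1}|^{2/(r-1)}.$$
A positive semidefinite Hermitian form $q$ in a standard complex Gaussian vector satisfies $\E\log q\ge\log\E q-1$, by diagonalization and concavity. As in Barvinok \cite{Bar}, applying this to one $g_l$ at a time gives $\E\log|f|^2\ge\log\E|f|^2-r$. Taking $y=y_k$, we obtain
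\begin{equation}\label{eq:gaplower}
\gap(\mathbf J^*)\ge\frac1{r-1}\sum_{l\ne k}\E\log|y_kB_l^{-1}|-O(r\ell).
\end{equation}
Some row of $B_kB_l^{-1}$ has norm at least one. Applying \eqref{eq:jensen} to suitable linear functionals, we see that
$$\E_g\log|y_kB_l^{-1}|\ge\max\big(\log|y_k^0B_l^{-1}|,\ \log\eps-1\big).$$
The second moment of $|y_k^0B_l^{-1}|$ is at least $m_{kl}^2$, and its fourth moment is at most a constant times the square of the second. By the Paley-Zygmund inequality it exceeds $m_{kl}/2$ with probability at least some $c>0$. So the $l$th term of the sum in \eqref{eq:gaplower} is at least $c\log m_{kl}-O(\ell)$. For a suitable $C_1$ we conclude that
$$\Theta\ge\ell,\qquad\log m=O(r\Theta).$$

Now drop the conditioning on $\mathbf J$. Fix $l\in\Lambda$ and multiply all vectors on the right by $B_l^{-1}$, which preserves $\Delta_0$ and $\Delta_1$. In the new coordinates $|h_{kj}|\le m$ for $k\ne l$, and $\|B_k\|,\|B_k^{-1}\|\le\sqrt r\,m$ for all $k$. Passing through any other index gives $|h_{lj}|\le\sqrt r\,m^2$. Put $\kappa:=n^2m^2$. On $\mathcal G$ we have $|y_k|\le\kappa$, whatever the sets $N_k$ are, and so $\Delta_1\le\kappa^r$. After conditioning on the $\xi_{kj}$ with $j\notin J_k^*$, Theorem \ref{thm:lsv} applies to the rows $y_k^0$. Since $r\ge\ell^2$, it gives $\Delta_0\ge\kappa^{-12r^3}$ with high probability. As $\log\kappa=O(r\Theta)$, the lemma follows.
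\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exchange}]
Choose $\mathbf J^*$ with the smallest gap, so that $0<\Theta\le\E\gap(\mathbf J)+C_1r\ell$. Let $\mathcal H$ be the event that both $\mathcal G$ and the conclusion of Lemma \ref{lem:depth} hold. We have $r^5W^{-1/4}=o(p)$ and $pr\ell=o(1)$. So the two lemmas give
$$\E\,1_{\mathcal H}\log(\Delta_1/\Delta_0)\le\frac rn+O(r^5W^{-1/4}\Theta)\le p\,\E\gap(\mathbf J)+o(1).$$
Now undo the initial conditioning. By \eqref{eq:L2}, the complement of $\mathcal H$ contributes $o(1)$. So the mean of \eqref{eq:change} is at most $o(1)$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:lsv}}\label{sec:lsv}

We split vectors into rich and poor ones as in \cite{TV1}, and pigeonhole over scales as in \cite{TV2}. A net for the rich vectors would have a size depending on $\kappa$. Instead we cover them by a random subspace, using the lazy vectors of Kahn, Koml\'os and Szemer\'edi \cite{KKS} and the level set argument of Hal\'asz \cite{Hal}.

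Let $\zeta$ be the difference of two independent copies of $\xi$, and choose $0<c_0\le1$ with $\P(|\zeta|\ge c_0)\ge c_0$. Let $x^\mu\in\{-1,0,1\}^r$ have independent symmetric coordinates, each nonzero with probability $\mu$. Put $\mu_0:=c_0/4$. For $w\in\C^r$, write $x\cdot w:=\sum_jx_jw_j$ and
$$\mathcal L(w,\beta):=\sup_{a\in\C}\P(|x^{\mu_0}\cdot w-a|\le\beta).$$

\begin{lemma}\label{lem:lazy}
There is $C_2\ge1$, independent of the dimension, such that $\P(|\sum_j\xi_jw_j-a|\le\beta)\le C_2\mathcal L(w,\beta)$ for all $w$, $a$ and $\beta>0$.
\end{lemma}

\begin{proof}
Take $\beta=1$, and let $\omega$ be a standard Gaussian vector in $\R^2=\C$. By the Fourier transform, the probability is at most
$$2\E e^{-|\sum\xi_jw_j-a|^2/2}\le2\E_\omega\exp\Big(-\frac12\sum_j\E_\zeta\big(1-\cos\langle\omega,\zeta w_j\rangle\big)\Big).$$
Restrict the inner expectation to $|\zeta|\ge c_0$ and apply Jensen's inequality. Since $e^{-2x}\le1-x$ on $[0,1/2]$, we get the bound
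$$2\sup_{|\zeta|\ge c_0}\E_\omega\prod_j\big(1-\mu_0+\mu_0\cos\langle\omega,\zeta w_j\rangle\big)=2\E e^{-c_0^2|x^{\mu_0}\cdot w|^2/2}.$$
Cover the plane by unit disks to finish.
\end{proof}

Fix the integer $N:=\lceil256C_2\rceil$ and put $\mu:=\mu_0/(2N^2)$. Let $s:=\lceil c_1r\rceil$, where $c_1<1/4$ is a small constant depending on $c_0$, and let $\gamma:=\mu c_1/2$.

\begin{lemma}\label{lem:swap}
Suppose that $w\in\C^r$ has more than $s$ nonzero coordinates and that $\mathcal L(w,0)\ge\rho\ge\frac12e^{-\gamma r}$. Then $\P(x^\mu\cdot w=0)\ge N\rho/2$.
\end{lemma}

\begin{proof}
By applying an additive map which is injective on the finitely many sums $x\cdot w$, we may assume that $w\in\Z^r$. On $\R/\Z$, let $f(\omega):=2\mu_0\sum_j\sin^2(\pi\omega w_j)$ and $T_x:=\{f\le x\}$. Fourier inversion gives
$$\rho\le\int e^{-f}=\int_0^\infty e^{-x}|T_x|\,dx,\qquad\P(x^\mu\cdot w=0)\ge\int e^{-f/N^2}=\int_0^\infty e^{-x}|T_{N^2x}|\,dx.$$
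Since $\sqrt f$ is subadditive, $T_{N^2x}$ contains the $N$-fold sumset of $T_x$. The mean of $f$ exceeds $\mu_0s$, so $|T_{N^2x}|<1$ for $x\le2\mu s$. For such $x$, the inequality $|A+B|\ge\min(1,|A|+|B|)$ on the circle gives $|T_{N^2x}|\ge N|T_x|$. Hence $\P(x^\mu\cdot w=0)\ge N(\rho-e^{-2\mu s})\ge N\rho/2$.
\end{proof}

The next lemma takes the place of the union bound over a net.

\begin{lemma}\label{lem:pin}
Let $E\subset\C^r$ be a subspace of dimension $s$, and let $\mathcal V$ be a set of vectors within distance $\beta$ of $E$. Suppose that $\P(|M_kv|\le\kappa^4\beta)\le\rho$ for all $v\in\mathcal V$ and all $k$. Then
$$\P(\|Mv\|_\infty\le\beta\text{ for some }v\in\mathcal V)\le\binom rs\rho^{r-s}.$$
\end{lemma}

\begin{proof}
Always $|M_k|\le\kappa^2$. Choose, among the restrictions of the rows to $E$, a basis of their span with maximal volume. This gives a set $R$ of $s$ rows such that, on $E$, every row is a combination of those in $R$ with coefficients of modulus at most one. Then every $v\in\mathcal V$ with $\max_{k\in R}|M_kv|\le\beta$ satisfies
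$$\|Mv\|_\infty\le\kappa^2\beta+s(1+\kappa^2)\beta\le\kappa^4\beta.$$
Now fix one of the $\binom rs$ candidates for $R$ and expose its rows. Using these rows only, select some $v\in\mathcal V$ with $\max_{k\in R}|M_kv|\le\beta$, if there is one. The other rows all satisfy $|M_kv|\le\kappa^4\beta$ with probability at most $\rho^{r-s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lsv}]
Put $\beta_j:=\kappa^{-10r(r+1-j)}$ for $0\le j\le r$, and $\rho_j(v):=\max_k\mathcal L(B_kv,\beta_j)$. A unit vector $v$ is \emph{poor} if $\rho_0(v)<e^{-\gamma r}$, and \emph{rich} otherwise. It is \emph{sparse} if, for some $k$, at most $s$ coordinates of $B_kv$ have modulus at least $\kappa^{-9}$.

\emph{Poor vectors.} For each $k$, let $v^k$ be a unit vector annihilated by the rows other than $M_k$ and depending only on them. If $\sigma_{\min}(M)\le\kappa^{-12r^2}\le\beta_0/r$, then $\|Mv^k\|_\infty\le\beta_0$ for some $k$; take the largest coordinate of a least left singular vector. By Lemma \ref{lem:lazy}, this happens with a poor $v^k$ with probability at most $C_2re^{-\gamma r}$. It remains to bound the probability that $\|Mv\|_\infty\le\beta_0$ for some rich $v$.

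\emph{Sparse vectors.} A sparse vector is within $\kappa^{-7}$ of the image, under some $B_k^{-1}$, of a coordinate subspace of dimension $s$. For any unit $v$ and any $k$, some coordinate of $B_kv$ has modulus at least $\kappa^{-3/2}$. Hence $\P(|M_kv|\le\kappa^{-3})\le\sqrt{1-c_0}$. By Lemma \ref{lem:pin}, the sparse vectors contribute at most
$$r\binom rs^2(1-c_0)^{(r-s)/2},$$
which is exponentially small if $c_1$ is small enough.

\emph{Rich non-sparse vectors.} If $v$ is rich, then $\rho_{j+1}(v)\le2\rho_j(v)$ for some $j<r$. So the rich non-sparse vectors fall into at most $r^3$ classes $\mathcal V$, each specified by $j$, $k$ and a power of two $\rho\ge\frac12e^{-\gamma r}$, on which
$$\mathcal L(B_kv,\beta_j)\ge\rho,\qquad\rho_{j+1}(v)\le4\rho.$$
Fix a class and a vector $v$ in it. There is a set $\mathcal X\subset\{-1,0,1\}^r$, of $x^{\mu_0}$-probability at least $\rho$, such that $|(x-x')\cdot B_kv|\le2\beta_j$ for all $x,x'\in\mathcal X$. A maximal independent set of such differences forms an integer matrix with norm at most $2r$ and Gram determinant at least one. Its least singular value is at least $(2r)^{-r}$. So $B_kv$ is within $\kappa^{2r}\beta_j<\kappa^{-9}$ of a vector $w$ for which $x\cdot w$ is constant on $\mathcal X$. This $w$ satisfies the hypotheses of Lemma \ref{lem:swap}.

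Draw independent copies $x_1,\dots,x_{r-s}$ of $x^\mu$, independently of $M$. A subspace of codimension at least $s$ contains $x^\mu$ with probability at most $(1-\mu)^s\le N\rho/4$. So with probability at least $(N\rho/4)^{r-s}$, the $x_i$ are linearly independent and all annihilate $w$. In that case
$$E:=\{v':x_i\cdot B_kv'=0\text{ for all }i\}$$
has dimension $s$ and passes within $\beta:=\kappa^{2r+1}\beta_j$ of $v$. The law of $E$ does not depend on $v$.

Given $E$ of dimension $s$, apply Lemma \ref{lem:pin} to the vectors of $\mathcal V$ within $\beta$ of $E$. As $\kappa^4\beta\le\beta_{j+1}$, Lemma \ref{lem:lazy} lets us do so with $4C_2\rho$ in place of $\rho$. By Fubini's theorem,
$$(N\rho/4)^{r-s}\,\P(\|Mv\|_\infty\le\beta_0\text{ for some }v\in\mathcal V)\le2^r(4C_2\rho)^{r-s}.$$
Each class therefore contributes at most $2^r16^{-(r-s)}\le2^{-r}$. Summing over the classes completes the proof.
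\end{proof}

\end{document}
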